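\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\title[Boundedness of K-semistable singularities]{On the boundedness of K-semistable singularities via isotropy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
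\newcommand{\bA}{\mathbb{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\aXD}{a_{(X,\Delta)}}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\divisor}{div}

\begin{document}

\begin{abstract}
In this article we give a short proof of the theorem of Liu, Moraga and
S\"u{\ss}, and of Zhuang, that a lower bound on the normalized volume bounds
K-semistable threefold singularities. The proof works in every dimension,
where the result is due to Xu and Zhuang, and it gives degree bounds that are
polynomial in the inverse of the volume. It uses neither the minimal model
program nor the boundedness of complements or of Fano varieties. We count the
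elements of $\CC^*$ that fix a point other than the vertex, and we show that
this number controls the degrees of the generators of the coordinate ring.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The normalized volume $\nvol$, introduced by Li~\cite{Li18}, is the central
invariant in the stability theory of klt singularities. A K-semistable
singularity is a klt cone whose normalized volume is computed by a grading
(see Definition~\ref{def:kss}). Any moduli theory for these cones has to
start from their boundedness. The following is the main theorem of Liu, Moraga
and S\"u{\ss}~\cite[Theorem~1]{LMS22}, found independently by
Zhuang~\cite{Zhu23}.

\begin{introthm}\label{introthm:3-dim}
Fix $\epsilon>0$ and a finite set $I\subset[0,1)\cap\QQ$. Then the
K-semistable threefold singularities $(X,\Delta;x)$ with
$\nvol(X,\Delta;x)>\epsilon$ and with the coefficients of $\Delta$ in $I$ are
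log bounded.
\end{introthm}

Both proofs pass through the bound of~\cite{Zhu24} for the log discrepancies
of Koll\'ar components over threefolds. The one in~\cite{LMS22} also uses
optimal destabilizations, Birkar's bound for
$\alpha$-invariants~\cite{Bir21}, multigraded Hilbert schemes, and a case
analysis of $\TT$-varieties of complexity one. Xu and Zhuang~\cite{XZ24} later
proved the theorem in every dimension, allowing real coefficients; see
also~\cite{HLQ24} for related results on infinite coefficient sets. They show
that the projective cones are log birationally bounded, improve the birational
model using the boundedness of complements~\cite{Bir19}, and recover $X$ by
running a minimal model program.

In this article, we bound the coordinate ring directly. Below, the degree of a
subvariety of $\bA^n$ is that of its closure in $\PP^n$, extended linearly to
divisors.

\begin{introthm}\label{introthm:effective}
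For each $d\geq 2$ there is a constant $C(d)$ with the following property. Let
$(X,\Delta;x)$ be a $d$-dimensional K-semistable singularity and set
$\Lambda=C(d)\cdot\nvol(X,\Delta;x)^{1-2d}$. Then there is a torus equivariant
closed embedding $(X;x)\subset(\bA^n;0)$ with
\[
n<\Lambda^d+d,\qquad \deg X\leq\Lambda^d,\qquad \deg\Delta\leq d\Lambda^{d+1}.
\]
In particular, for $\epsilon,\eta>0$, those $(X,\Delta;x)$ for which
$\nvol(X,\Delta;x)>\epsilon$ and the nonzero coefficients of $\Delta$ are at
least $\eta$ are log bounded.
\end{introthm}

The last assertion is \cite[Conjecture~1]{LMS22}, and it contains
Theorem~\ref{introthm:3-dim}.

To prove Theorem~\ref{introthm:effective}, we start as in \cite{Zhu23,XZ24}.
We approximate the minimizer by a $\CC^*$-action, of log discrepancy $r$ say,
and retain from K-semistability only a lower bound for log canonical
thresholds. The task is to generate the coordinate ring in degrees at most a
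constant times $r$. Koll\'ar's effective base point free theorem~\cite{Kol93}
does not achieve this. It involves the least common multiple of the orders of
the isotropy groups, which can be far larger than $r$
(see Example~\ref{ex:running}). We work instead with the \emph{union} of the
isotropy groups,
\[
\Omega:=\{\zeta\in\CC^*\mid \zeta\cdot y=y\text{ for some }
y\in X\setminus\{x\}\}.
\]
The Hilbert quasi-polynomial of any graded module satisfies a linear
recurrence of order $d\cdot\#\Omega$. With this observation, Koll\'ar's method
gives the following statement, in which stability plays no role.

\begin{introthm}\label{introthm:generation}
Let $(X,\Delta;x)$ be a log Fano cone singularity of dimension $d\geq2$ with
respect to a $\CC^*$-action. Then the coordinate ring of $X$ is generated in
degrees at most $d^{d+2}\cdot\#\Omega$.
\end{introthm}

It remains to bound $\#\Omega$ by a constant times $r$, which we do in
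Section~\ref{sec:isotropy}. If an isotropy group has order $e$, then graded
pieces whose degrees are distinct modulo $e$ are no larger, taken together,
than a space of polynomials in $d-1$ variables. On the other hand, Poisson
summation shows that the ring has $d$-dimensional growth already in degrees
comparable to $r$. Hence $e$ divides one of a bounded number of differences of
such degrees.

Besides basic properties of cones and of the normalized volume, the proof
relies on resolution of singularities, Kawamata--Viehweg vanishing, the
semicontinuity of log canonical thresholds, the Lefschetz fixed point formula,
and the Brian\c{c}on--Skoda theorem. No result of
\cite{LMS22,Zhu24,Zhu23,XZ24} is used.

\section{Preliminaries}\label{sec:prel}

In this section, we collect what we need about log canonical thresholds and
cone singularities. We work over $\CC$ with the terminology of~\cite{KM98}. As
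in the definition of log Fano cones in~\cite{LMS22}, boundaries are effective
$\QQ$-divisors. Log discrepancies are denoted by $\aXD$. Recall that the
variety underlying a klt pair has rational singularities, and so is
Cohen--Macaulay \cite[Theorems~5.10 and~5.22]{KM98}.

\subsection{Log canonical thresholds}
We use the convention that the zero function has log canonical threshold $0$.

\begin{lemma}\label{lem:lct}
Let $(Y,\Delta_Y)$ be an affine klt pair.
\begin{enumerate}
\item For a finite-dimensional space $W$ of regular functions and $c\geq0$,
the set of $(z,f)\in Y\times W$ with $\lct_z(Y,\Delta_Y;f)\leq c$ is closed.
\item If $f\in\m_y^k$ with $k\geq1$, then
$\lct_y(Y,\Delta_Y;f)\leq\dim Y/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is the lower semicontinuity of thresholds, see
\cite[Proposition~2.1]{Amb16}. At a smooth point, the second follows by
blowing up the point. In general, write
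$f=\sum_{|\beta|=k}g_\beta\cdot(u-u(y))^\beta$ in affine coordinates $u$.
Replace $u(y)$ by $u(z)$ for smooth points $z$ tending to $y$, and apply~(1).
\end{proof}

\subsection{Log Fano cones and K-semistability}
In this subsection, we fix the definitions and recall the description of a
cone in terms of its base.

\begin{definition}\label{def:kss}
A \emph{log Fano cone singularity} $(X,\Delta;x)$ is an affine klt pair,
$X=\Spec R$, with an effective action of a torus $\TT$ that preserves
$\Delta$, and a fixed point $x$ lying in every orbit closure. A
\emph{polarization} is a real cocharacter $\xi$ that is positive on the
nonzero weights of $R$. We identify it with the valuation given by the lowest
$\xi$-weight. We always assume $d:=\dim X\geq2$.

For a valuation $v$ centered at $x$ one sets
\[
\vol(v)=\limsup_{t\to\infty}\frac{\dim R/\{f\mid v(f)\geq t\}}{t^d/d!},
\qquad \nvol(v)=\aXD(v)^d\vol(v),
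\]
and $\nvol(X,\Delta;x)$ is the infimum of $\nvol(v)$ over all $v$ of finite
log discrepancy. The cone is a \emph{K-semistable singularity} if some
polarization attains this infimum (cf.~\cite[Theorem~2.34]{LX18}).
\end{definition}

The function $\nvol$ is invariant under scaling and continuous on
polarizations \cite[Theorem~2.15(3) and Proposition~2.39]{LX18}. Moreover,
$\nvol(X,\Delta;x)\leq d^d$ by \cite[Theorem~1.6]{LiuX19}.

\begin{definition}
A class of singularities $(X,\Delta;x)$ is \emph{log bounded} if there are a
morphism $\mathcal X\to S$ of schemes of finite type, a closed subscheme
$\mathcal B\subset\mathcal X$, and a section, such that every
$(X,\supp\Delta;x)$ in the class is isomorphic to a fibre of these data.
\end{definition}

\begin{construction}\label{con:base}
Let $\xi$ be a polarization that is a primitive lattice point. It defines an
effective $\CC^*$-action on $X$ and a grading $R=\bigoplus_{m\geq0}R_m$. We set
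\[
r:=\aXD(\xi)>0,\qquad h(m):=\dim R_m,\qquad V:=\Proj R,
\]
so that $\sum_{m\leq M}h(m)\sim\vol(\xi)M^d/d!$. The following facts are
standard, see \cite{Dem88,Kol04} and \cite[Lemma~2.18]{LX18}.
\begin{enumerate}
\item[(a)] There is an ample $\QQ$-Cartier $\QQ$-divisor $L$ on $V$ with
$R_m=H^0(V,\lfloor mL\rfloor)$. For $0\neq f\in R_m$, the effective divisor
$D_f:=\divisor_V(f)+mL$ is supported exactly on the zero set of $f$. For a
prime divisor $E$ over $V$ we write $\ord_E(f):=\ord_E(D_f)$.
\item[(b)] There is a klt pair $(V,B)$ with $K_V+B\sim_\QQ-rL$, whose log
discrepancies we denote by $a(E)$. If $E\subset V$ and $\coeff_EL$ has
denominator $n_E$, then $a(E)=(1-c_E)/n_E\leq1/n_E$, where $c_E$ is the
coefficient of $\Delta$ along the preimage of $E$.
\item[(c)] If $y\in X\setminus\{x\}$ lies over $p\in V$, then
$\lct_y(X,\Delta;f)=\lct_p(V,B;D_f)$.
\item[(d)] For $s>0$, the valuation
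$\sum_jg_j\mapsto\min\{j+s\ord_E(g_j)\mid g_j\neq0\}$, where $g_j\in R_j$, is
centered at $x$ and has log discrepancy $r+s\,a(E)$.
\item[(e)] For sufficiently divisible $l$, the sheaf $\CO_X(l(K_X+\Delta))$ is
generated by a homogeneous section of degree $lr$.
\end{enumerate}
Statements (b)--(e) reduce to the case of ordinary cones
\cite[Section~3.1]{Kol13}: if $qL$ is Cartier, then $X\to X/\mu_q$ is a finite
crepant morphism onto the cone over $(V,B)$ with respect to $qL$.
\end{construction}

\subsection{A Lichnerowicz type inequality}
In this subsection, we derive the only consequence of K-semistability that we
use.

\begin{notation}\label{not:kss}
Let $(X,\Delta;x)$ be a K-semistable singularity. By continuity, we can choose
$\xi$ as in Construction~\ref{con:base} with
$\nvol(\xi)\leq\frac43\nvol(X,\Delta;x)$. We set
\[
\rho:=\frac r{3d},\qquad\delta:=\rho^d\vol(\xi),\qquad\text{so that}\qquad
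\frac{\nvol(X,\Delta;x)}{(3d)^d}\leq\delta\leq1.
\]
\end{notation}

The next lemma is a form of the Lichnerowicz obstruction~\cite{GMSY07} and of
the bound for $\alpha$-invariants in~\cite{FO18}. Up to the constant, it is
also a case of \cite[Lemma~3.4]{Zhu24}. We include a proof.

\begin{lemma}\label{lem:lich}
In Notation~\ref{not:kss}, let $0\neq f\in R_m$ with $m>0$. Then
$\lct_y(X,\Delta;f)\geq\rho/m$ for all $y\neq x$. In particular, $m\geq\rho$.
\end{lemma}

\begin{proof}
Let $E$ compute $c:=\lct(V,B;D_f)$, and let $v$ be the valuation of
Construction~\ref{con:base}(d) for $s=m/\ord_E(f)$. Then $v\geq\xi$ on $R$,
$v(f)=2m$, and $\aXD(v)=r+cm$. Choose a graded vector space complement $S$ of
$fR$ in $R$. Since $R=\bigoplus_{j\geq0}f^jS$, the colength of the ideal
$\{v\geq t\}$ is at most
\[
\sum_{j\geq0}\dim S_{<t-2jm}\leq\frac12\sum_{j\geq0}\dim S_{<t+m-jm}
=\frac12\dim R_{<t+m}.
\]
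Hence $\vol(v)\leq\frac12\vol(\xi)$, and
\[
\tfrac34r^d\vol(\xi)\leq\nvol(X,\Delta;x)\leq\nvol(v)
\leq\tfrac12(r+cm)^d\vol(\xi).
\]
This gives $cm/r\geq(3/2)^{1/d}-1>1/(3d)$, which is the first claim by
Construction~\ref{con:base}(c). The second follows because the threshold is at
most $1$ at a zero $y\neq x$ of $f$.
\end{proof}

\section{Hilbert quasi-polynomials and degrees of generators}
\label{sec:generation}

The aim of this section is Theorem~\ref{introthm:generation}. Throughout,
$(X,\Delta;x)$ is any log Fano cone singularity, graded as in
Construction~\ref{con:base}. By an \emph{isotropy group} we mean the
stabilizer $\mu_e\subset\CC^*$ of a point $y\neq x$. Its order $e$ divides the
degree of each homogeneous function that is nonzero at $y$. As $R$ is finitely
generated, the union $\Omega$ of the isotropy groups is finite.

\begin{example}\label{ex:running}
Let $X=\bA^2$ with weights $(k,k+1)$. Then $r=2k+1$, and $\nvol(\xi)$ tends to
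$\nvol(\bA^2;0)=4$ as $k\to\infty$. The first Cartier multiple of $L$ is
$k(k+1)L$, whereas $\Omega=\mu_k\cup\mu_{k+1}$ has only $2k$ elements.
\end{example}

\subsection{Hilbert quasi-polynomials}
A \emph{quasi-polynomial} is a function on $\ZZ$ that is polynomial on each
residue class modulo some positive integer. It is determined by its values at
large integers. The relation between poles of Hilbert series and isotropy
groups in the next lemma is well known, see~\cite{Der05}.

\begin{lemma}\label{lem:quasi-polynomial}
Let $Q$ be a finitely generated graded $R$-module. For $m\gg0$, the dimension
of $Q_m$ is given by a quasi-polynomial of the form
\[
P_Q(m)=\sum_{\zeta\in\Omega}p_\zeta(m)\zeta^m,\qquad
p_\zeta\in\CC[t],\quad\deg p_\zeta<d.
\]
If $P_Q$ vanishes at $d\cdot\#\Omega$ consecutive integers, then $P_Q=0$.
\end{lemma}

\begin{proof}
If finitely many homogeneous functions $f_i$ have $x$ as their only common
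zero, then $Q$ is finite over the polynomial ring in the $f_i$. Its Hilbert
series is then a Laurent polynomial divided by $\prod_i(1-t^{\deg f_i})$.
Taking a system of parameters, we see that the poles in $\CC^*$ have order at
most $d$.

Let $\zeta\in\CC^*\setminus\Omega$. For each $y\neq x$, some homogeneous $f$
separates $y$ from $\zeta\cdot y$, which means that $f(y)\neq0$ and
$\zeta^{\deg f}\neq1$. Choosing the $f_i$ among these functions, we see that
$\zeta^{-1}$ is not a pole. The formula now follows by partial fractions. It
shows that $P_Q$ satisfies the linear recurrence with characteristic
polynomial $\prod_{\zeta\in\Omega}(t-\zeta)^d$, and this gives the last claim.
\end{proof}

For multiplier ideals we can say from which degree on the formula holds. Let
$\pi\colon V'\to V$ be a projective resolution. Write $L'=\pi^*L$ and
$K_{V'}+B'=\pi^*(K_V+B)$. Let $G$ be an effective $\QQ$-divisor on $V'$ such
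that $L'$, $B'$ and $G$ are supported on one simple normal crossing divisor.
We denote by $J(G)\subset R$ the ideal spanned by the homogeneous $f$ with
\begin{equation}\label{eq:multiplier}
\ord_E(f)+a(E)>\coeff_EG\qquad\text{for all prime divisors }E\subset V'.
\end{equation}

\begin{lemma}\label{lem:vanishing}
If $w\geq0$ and $(w+r)L'-G$ is nef and big, then $\dim J(G)_m=P_{J(G)}(m)$ for
all $m\geq w$.
\end{lemma}

\begin{proof}
Set $N_m=\lceil mL'-B'-G\rceil$. A rational function $f$ on $V$ is a section
of $N_m$ if and only if the divisor $D_f=\divisor_V(f)+mL$ satisfies
\eqref{eq:multiplier}. For $E\subset V$ we have
$\ord_E(D_f)\in\frac1{n_E}\ZZ$ and $a(E)\leq1/n_E$, so \eqref{eq:multiplier}
forces $D_f\geq0$. Therefore $H^0(V',N_m)=J(G)_m$.

For $m\geq w$, the divisor $mL'-B'-G-K_{V'}\sim_\QQ(m+r)L'-G$ is nef and big,
and its fractional part has simple normal crossing support. By
Kawamata--Viehweg vanishing, $\dim J(G)_m=\chi(V',N_m)$. Finally, if $qL'$ is
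integral, then $N_{m+jq}=N_m+jqL'$. So $\chi(V',N_m)$ is a quasi-polynomial in
$m$, and it must be $P_{J(G)}$.
\end{proof}

\begin{corollary}\label{cor:signs}
We have $P_R(m)=h(m)$ for $m\geq0$, and $(-1)^{d-1}P_R(m)\geq0$ for $m<0$.
\end{corollary}

\begin{proof}
Since $J(0)=R$, the first claim is Lemma~\ref{lem:vanishing} for $G=0$. Being
Cohen--Macaulay, $R$ is free over a polynomial ring in $d$ variables of a
common degree $q$. A basis element of degree $j\geq0$ contributes
$(k+1)\cdots(k+d-1)/(d-1)!$ to $P_R(m)$ if $k=(m-j)/q$ is an integer, and
nothing otherwise. For $m<0$ we have $k<0$, so this product is zero or has
sign $(-1)^{d-1}$.
\end{proof}

\subsection{Cutting down the base locus}
For an integer $w\geq0$, let $Z_w\subset V$ be the common zero set of
$R_1,\dots,R_w$, so that $Z_0=V$. We set $N:=d\cdot\#\Omega$. The following
argument is that of Koll\'ar~\cite{Kol93}. The only change is that
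Lemma~\ref{lem:quasi-polynomial} replaces the bound for the number of roots of
a polynomial.

\begin{proposition}\label{prop:base-locus}
No irreducible component $Z$ of $Z_w$ is contained in $Z_{dw+N}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:quasi-polynomial} and Corollary~\ref{cor:signs}, one of
$R_1,\dots,R_N$ is nonzero. This settles the case $Z=V$, so assume $Z\neq V$.

Choose $k>dw$, divisible by $1,\dots,w$, such that $kL$ is Cartier. Let
$f_0\in R_k$ be a general element of the span of the powers $f^{k/m}$, for
$f\in R_m$ and $1\leq m\leq w$. Take a log resolution $\pi\colon V'\to V$ of
$B$, $L$ and $D_{f_0}$ that carries an effective exceptional $\QQ$-divisor $H$
with $-H$ relatively ample. We make two observations about prime divisors
$E\subset V'$.
\begin{itemize}
\item Some $E$ with $\pi(E)\supseteq Z$ has
$a(E)\leq\frac{dw}k\ord_E(f_0)$. Indeed, $f_0\in\m_y^{k/w}$ for every $y$ over
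$Z$. By Lemma~\ref{lem:lct}(2) and Construction~\ref{con:base}(c), the
threshold of $D_{f_0}$ at a general point of $Z$ is at most $dw/k$.
\item Every $E$ with $\pi(E)\supsetneq Z$ has $a(E)>\frac{dw}k\ord_E(f_0)$.
Indeed, $\pi(E)\not\subset Z_w$, the pair $(V,B+D_{f_0})$ is log canonical
outside $Z_w$ by Bertini's theorem, and $dw/k<1$.
\end{itemize}
Set $\Gamma=\frac1k\pi^*D_{f_0}+H$. After scaling down $H$, we may assume that
$a(E)>dw\cdot\coeff_E\Gamma$ whenever $\pi(E)\supsetneq Z$, and that $rL'-tH$
is ample for $0<t\leq dw$. Let $t$ be the largest number such that
\[
a(E)\geq t\cdot\coeff_E\Gamma\qquad\text{whenever }\pi(E)\supseteq Z,
\]
and let $E_1,\dots,E_\nu$ be those among these divisors for which equality
holds. Then $0<t\leq dw$, and $\pi(E_i)=Z$ for all $i$. We put
\[
G=t\Gamma,\qquad G'=G-\tau(E_1+\dots+E_\nu),\qquad Q=J(G')/J(G),
\]
with $\tau>0$ small and rational. The divisor
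$(dw+r)L'-G\sim_\QQ(dw-t)L'+(rL'-tH)$ is ample, and hence so is $(dw+r)L'-G'$.
By Lemma~\ref{lem:vanishing}, we have $\dim Q_m=P_Q(m)$ for $m\geq dw$.

Choose a homogeneous $g$ of positive degree that does not vanish identically
on $Z$, but vanishes on $\pi(E)$ for each component $E$ of $G$ with
$\pi(E)\not\supseteq Z$. By \eqref{eq:multiplier}, all high powers of $g$ lie
in $J(G')\setminus J(G)$. Thus $P_Q\neq0$. By
Lemma~\ref{lem:quasi-polynomial}, there is an element
$f\in J(G')_m\setminus J(G)_m$ with $dw<m\leq dw+N$. For this $f$, the
inequality \eqref{eq:multiplier} for $G$ fails at some $E_i$. This means
$\ord_{E_i}(f)=0$, so $f$ does not vanish identically on $\pi(E_i)=Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{introthm:generation}]
Starting from $Z_0=V$, each application of Proposition~\ref{prop:base-locus}
lowers the dimension of the base locus. Hence $Z_w=\emptyset$ for
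$w=(1+d+\dots+d^{d-1})N\leq d^dN$. So the ideal $\mathfrak b$ generated by
$R_1,\dots,R_w$ is $\m_x$-primary, and $R$ is finite over the subalgebra $S$
that these spaces generate.

Let $f\in R_m$ with $m>dw$. It satisfies an equation
$f^k+s_1f^{k-1}+\dots+s_k=0$ with $s_j\in S_{jm}\subset\mathfrak b^{jd}$, so it
is integral over $\mathfrak b^d$. In the local ring of a $d$-dimensional
rational singularity, the integral closure of the $d$-th power of an ideal is
contained in the ideal. This is the Brian\c{c}on--Skoda theorem of Lipman and
Teissier \cite[Theorem~2.1]{LT81}. Hence $f\in\mathfrak b$, and $f$ is a
polynomial in elements of lower degree. Thus $R$ is generated in degrees at
most $dw\leq d^{d+2}\cdot\#\Omega$.
\end{proof}

\section{Isotropy groups of K-semistable singularities}\label{sec:isotropy}

In this section, we keep Notation~\ref{not:kss} and bound $\#\Omega/\rho$ in
terms of $d$ and $\delta$. We do so by comparing an upper and a lower estimate
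for the Hilbert function $h$.

\subsection{Counting functions on a slice}
We will move a function of high multiplicity from a general point to a given
point, as Angehrn and Siu do in~\cite{AS95}. The following standard fact
allows us to make the limit an eigenvector of the isotropy group.

\begin{lemma}\label{lem:fixed-point}
Let a finite cyclic group act on a variety $Y$ with rational singularities,
fixing a point $y$. Let $\pi\colon Y'\to Y$ be an equivariant projective
resolution such that $F=\pi^{-1}(y)_{\rm red}$ is a simple normal crossing
divisor. Then the group fixes a point of $F$.
\end{lemma}

\begin{proof}
By Hodge theory, $H^i(F,\CC)\to H^i(F,\CO_F)$ is surjective. Since
$H^i(F,\CC)=(R^i\pi_*\CC)_y$, this map factors through
$(R^i\pi_*\CO^{\rm an}_{Y'})_y$, which is zero for $i>0$ (cf.~\cite{Ste83}).
As $F$ is connected, a generator $\gamma$ of the group has
$\sum_i(-1)^i\operatorname{tr}(\gamma\mid H^i(F,\CO_F))=1$. By the Lefschetz
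formula of Baum, Fulton and Quart~\cite{BFQ79}, this sum is zero for an
automorphism of finite order of a projective scheme that has no fixed point.
\end{proof}

\begin{proposition}\label{prop:slice}
Let $\mu_e$ be an isotropy group and $M>0$. Let $A$ be a set of integers in
$[0,M]$ that are pairwise incongruent modulo $e$. Then
\[
\sum_{m\in A}h(m)\leq\Big(\frac{dM}\rho+1\Big)^{d-1}.
\]
\end{proposition}

\begin{proof}
Let $\mu_e$ be the stabilizer of $y\neq x$, and choose a homogeneous $g$ of
positive degree with $g(y)=1$. The action map $\CC^*\times\{g=1\}\to X$ is
\'etale, being the cover of $\{g\neq0\}$ obtained by extracting a root of $g$.
Hence the connected component $Y$ of $\{g=1\}$ through $y$ is a normal variety
of dimension $d-1$. It is preserved by $\mu_e$, and $(Y,\Delta_Y)$ is klt for
$\Delta_Y=\Delta|_Y$. The pullback of a homogeneous $f$ to $\CC^*\times Y$ is
$f|_Y$ times a unit. So Lemma~\ref{lem:lich} gives
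\begin{equation}\label{eq:lower}
\lct_y(Y,\Delta_Y;f|_Y)=\lct_y(X,\Delta;f)\geq\rho/M
\qquad\text{for }0\neq f\in R_m,\ m\in A.
\end{equation}

Set $W=\bigoplus_{m\in A}R_m$ and $k=\lfloor dM/\rho\rfloor+1$, and suppose
that $\dim W>k^{d-1}$. For a smooth point $z\in Y$ we have
$\dim\CO_{Y,z}/\m_z^k\leq k^{d-1}$, and therefore
\[
K_z:=\{f\in W\mid f|_Y\in\m_z^k\}\neq0.
\]
The assignment $z\mapsto K_z$ is a $\mu_e$-equivariant rational map from $Y$
to a Grassmannian of $W$. Resolving it equivariantly, we obtain
$\pi\colon Y'\to Y$ as in Lemma~\ref{lem:fixed-point} and an invariant
subbundle $K\subset Y'\times W$ of positive rank. We claim that
\begin{equation}\label{eq:upper}
\lct_{\pi(z)}(Y,\Delta_Y;f|_Y)\leq\frac{d-1}k\qquad\text{for all }(z,f)\in K.
\end{equation}
Indeed, this holds for general $z$ by Lemma~\ref{lem:lct}(2), and it is a
closed condition on the irreducible variety $K$ by Lemma~\ref{lem:lct}(1).

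By Lemma~\ref{lem:fixed-point}, there is a fixed point $z\in\pi^{-1}(y)$. The
fibre of $K$ over $z$ is a nonzero representation of $\mu_e$, so it contains
an eigenvector $f$. The summands $R_m$ of $W$ have distinct characters, so $f$
lies in one of them. Since $(d-1)/k<\rho/M$, the inequalities \eqref{eq:lower}
and \eqref{eq:upper} contradict each other.
\end{proof}

As a first consequence we bound each single isotropy group. The estimate is of
the same kind as Liu's comparison of local and global volumes~\cite{Liu18}.

\begin{corollary}\label{cor:order}
Every isotropy group has order $e\leq d!\,d^{d-1}\rho/\delta$.
\end{corollary}

\begin{proof}
Cut $\{0,\dots,je-1\}$ into $j$ blocks of $e$ consecutive integers.
Proposition~\ref{prop:slice} gives
$\sum_{m<je}h(m)\leq j(dje/\rho+1)^{d-1}$. Dividing by $j^d$ and letting
$j\to\infty$, we get $\vol(\xi)e^d/d!\leq(de/\rho)^{d-1}$.
\end{proof}

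\subsection{A lower bound for the Hilbert function}
We now show that $R$ attains its asymptotic growth, up to a constant, at the
scale of the largest isotropy group. We use a test function with prescribed
signs and compactly supported Fourier transform. This device goes back to
Beurling and Selberg; see~\cite{CE03} for a similar use of Poisson summation.

\begin{proposition}\label{prop:growth}
There are constants $b,c>0$, depending only on $d$, with the following
property. If $s$ is a real number and all isotropy groups have order at most
$s$, then
\[
\sum_{0\leq m\leq bs}h(m)\geq c\vol(\xi)s^d.
\]
\end{proposition}

\begin{proof}
Write $\hat\psi(\theta)=\int\psi(t)\exp(-2\pi i\theta t)\,dt$. Fix a nonzero
Schwartz function $\psi\geq0$ on $\RR$ with $\hat\psi$ supported in $(-1,1)$.
For instance, take $\psi=|\hat\beta|^2$ for a bump function $\beta$ supported
in $(-\frac12,\frac12)$. Let $q_j$ be the monic orthogonal polynomial of
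degree $j$ for the measure $\psi\,dt$. After translating $\psi$, we may assume
that the real roots of $q_{d+1}-q_{d-1}$ lie in an interval $[0,b]$ with
$b>0$. Then $\phi:=(q_{d-1}-q_{d+1})\psi$ has the following properties:
\begin{enumerate}
\item $\hat\phi$ is supported in $(-1,1)$;
\item $\phi(t)\leq0$ for $t>b$, and $(-1)^{d-1}\phi(t)\leq0$ for $t<0$;
\item $\int t^j\phi\,dt=0$ for $0\leq j<d-1$, and
$\int t^{d-1}\phi\,dt=\int q_{d-1}^2\psi\,dt=:c_0>0$.
\end{enumerate}

Write $P_R(m)=\sum_{\zeta\in\Omega}p_\zeta(m)\zeta^m$ as in
Lemma~\ref{lem:quasi-polynomial}. The terms with $\zeta\neq1$ contribute
$O(M^{d-1})$ to $\sum_{m\leq M}h(m)$. Hence the coefficient of $t^{d-1}$ in
$p_1$ is $\vol(\xi)/(d-1)!$.

By (1), the function $g_\zeta(t)=p_\zeta(t)\phi(t/s)$ has Fourier transform
supported in $(-1/s,1/s)$. For $\zeta=\exp(2\pi i\theta)$, Poisson summation
reads
\[
\sum_{m\in\ZZ}g_\zeta(m)\zeta^m=\sum_{j\in\ZZ}\hat g_\zeta(j-\theta).
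\]
Here $\theta$ is a fraction with denominator at most $s$, so either $j=\theta$
or $|j-\theta|\geq1/s$. Thus the sum is zero for $\zeta\neq1$, and it equals
$\int g_1\,dt$ for $\zeta=1$. Using (3), we obtain
\[
\sum_{m\in\ZZ}P_R(m)\phi(m/s)=\int p_1(t)\phi(t/s)\,dt
=\frac{c_0}{(d-1)!}\vol(\xi)s^d.
\]
By (2) and Corollary~\ref{cor:signs}, the terms on the left with
$m\notin[0,bs]$ are nonpositive. Each remaining term is at most
$h(m)\max|\phi|$, and the claim follows.
\end{proof}

\subsection{The union of the isotropy groups}
The two estimates combine by the pigeonhole principle.

\begin{proposition}\label{prop:omega}
There is a constant $C_1$, depending only on $d$, such that
$\#\Omega\leq C_1\delta^{1-2d}\rho$.
\end{proposition}

\begin{proof}
Fix $\kappa\geq d!\,d^{d-1}$, depending only on $d$, with
$c\kappa>(db+1)^{d-1}$. Set
\[
\lambda=\kappa/\delta\geq1,\qquad M=b\lambda\rho,\qquad
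U=(dM/\rho+1)^{d-1}=(db\lambda+1)^{d-1}.
\]
By Corollary~\ref{cor:order}, we may apply Proposition~\ref{prop:growth} with
$s=\lambda\rho$. This gives
\[
\sum_{0\leq m\leq M}h(m)\geq c\delta\lambda^d=c\kappa\lambda^{d-1}>U.
\]
Let $A$ be a minimal set of integers in $[0,M]$ with $\sum_{m\in A}h(m)>U$.
Then $\#A\leq U+1$. By Proposition~\ref{prop:slice}, for every isotropy group
$\mu_e$ there are $m>m'$ in $A$ with $e\mid m-m'$. Hence
\[
\Omega\subset\bigcup_{m,m'\in A,\ m>m'}\mu_{m-m'},
\]
and $\#\Omega\leq(U+1)^2M$. The right-hand side is at most
$\lambda^{2d-1}\rho$ times a constant depending only on $d$.
\end{proof}

\section{Boundedness for K-semistable singularities}\label{sec:bounded}

In this section, we turn the bound for the degrees of the generators into
Theorems~\ref{introthm:effective} and~\ref{introthm:3-dim}.

\begin{proof}[Proof of Theorem~\ref{introthm:effective}]
We use Notation~\ref{not:kss}. By Theorem~\ref{introthm:generation} and
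Proposition~\ref{prop:omega}, we can choose $C(d)$ so that $R$ is generated in
degrees at most $\Lambda\rho$. Let $u_1,\dots,u_n$ be a minimal system of
$\TT$-homogeneous generators, and let $X\subset\bA^n$ be the resulting
embedding. Together with Lemma~\ref{lem:lich}, we have
\[
\rho\leq\deg u_i\leq\Lambda\rho\qquad\text{for all }i.
\]

A polynomial of ordinary degree at most $k$ restricts to an element of
$R_{\leq k\Lambda\rho}$. Comparing dimensions for $k\to\infty$, we get
\[
\deg X\leq(\Lambda\rho)^d\vol(\xi)=\Lambda^d\delta\leq\Lambda^d.
\]
The variety $X$ lies in no hyperplane, so $\deg X\geq n-d+1$. This bounds $n$.

To bound $\Delta$, we may assume that $u_1,\dots,u_d$ are algebraically
independent. Then $\omega=\mathrm du_1\wedge\dots\wedge\mathrm du_d$ is a
nonzero section of $\CO_X(K_X)$, homogeneous of degree at most $d\Lambda\rho$.
Let $\sigma$ be the generator of $\CO_X(l(K_X+\Delta))$ from
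Construction~\ref{con:base}(e), and write $\omega^{\otimes l}=g\sigma$. The
function $g\in R$ is homogeneous of degree at most $ld\Lambda\rho$, and
$\divisor_X(g)=l\divisor_X(\omega)+l\Delta\geq l\Delta$. Since
$\deg u_i\geq\rho$, it is the restriction of a polynomial of ordinary degree
at most $ld\Lambda$. By B\'ezout's theorem,
$l\deg\Delta\leq ld\Lambda\deg X$. Hence $\deg\Delta\leq d\Lambda^{d+1}$.

Finally, suppose that $\nvol(X,\Delta;x)>\epsilon$ and that the nonzero
coefficients of $\Delta$ are at least $\eta$. Then $n$, $\deg X$ and
$\deg\supp\Delta\leq\eta^{-1}\deg\Delta$ are bounded in terms of $d$,
$\epsilon$ and $\eta$. So the closures of $X$ and $\supp\Delta$ in $\PP^n$ are
parametrized by finitely many Chow varieties. We stratify the products of
these, restrict the corresponding families to $\bA^n$, and mark the origin.
This gives a log bounding family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{introthm:3-dim}]
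Apply Theorem~\ref{introthm:effective} with $d=3$ and with $\eta$ the least
positive element of $I\cup\{1\}$.
\end{proof}

\begin{remark}
The bounding family can be made to record the coefficients and the torus
action. If the coefficients lie in a finite set $I$, we use one Chow variety
for the part of $\Delta$ with each given coefficient. Moreover, $\TT$ lies in
the identity component of the stabilizer of the Chow point of $(X,\Delta)$ in
the diagonal torus $(\CC^*)^n$. A torus acting on a variety has only finitely
many stabilizers. Restricting to the fixed loci of their identity components,
we obtain finitely many torus invariant bounding families.
\end{remark}

\end{document}
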